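\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\tO}{\tilde{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\rank}{\mathsf{rank}}
\newcommand{\sspan}{\mathsf{span}}
\newcommand{\slack}{\mathsf{slack}}
\newcommand{\src}{\mathsf{s}}
\newcommand{\snk}{\mathsf{t}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Improve}{\textnormal{\textsc{Improve}}}

\title{Faster Matroid Intersection via Predicted Covers}
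\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give faster randomized algorithms for exact matroid intersection. For $n$ elements and optimum size $r$, the best previous bound was $\tO(n\sqrt r)$, both for rank queries [Chakrabarty-Lee-Sidford-Singla-Wong FOCS'19] and for time and dynamic rank queries [Blikstad-Mukhopadhyay-Nanongkai-Tu STOC'23].

\medskip\noindent\textbf{Dynamic rank oracle.} We solve the problem in $\tO(nr^{1/3}+n^{2/3}r)$ time and dynamic rank queries, a polynomial improvement whenever $n\ge r^{3/2+\Omega(1)}$. For colorful spanning tree and graphic matroid intersection on simple graphs this gives $\tO(|E|^{2/3}|V|)$ time, which on dense graphs beats the $\tO(|E|\sqrt{|V|})$ bounds of Gabow-Stallmann [ICALP'85] and Gabow-Xu [FOCS'89].

\medskip\noindent\textbf{Traditional rank oracle.} We solve the problem with $\tO(n+\min\{(nr)^{3/4},r^2\})$ rank queries. This is a polynomial improvement whenever $n\ge r^{1+\Omega(1)}$, and it is optimal up to logarithmic factors for $n\ge r^2$.
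\end{abstract}

\section{Introduction}

Bipartite matching, colorful spanning tree, and many other graph problems ask for a largest set that is independent in two matroids $\cM_1=(U,\cI_1)$ and $\cM_2=(U,\cI_2)$. This is the \emph{matroid intersection} problem. Throughout, $n=|U|$, $r$ is the size of an optimal solution, and $\tO$ hides $\mathrm{polylog}(n)$ factors.

Chakrabarty, Lee, Sidford, Singla, and Wong~\cite{CLSSW19} solved the problem with $\tO(n\sqrt r)$ rank queries, using Cunningham's blocking-flow framework~\cite{Cun86}. They spend $\tO(n/\epsilon)$ queries on a $(1-\epsilon)$-approximation and $\tO(n)$ queries on each of the remaining $\epsilon r$ augmenting paths. There has since been much progress on approximate and weighted versions~\cite{Qua24,BT25,HK26,Ter26,EN26}. To our knowledge, however, the exact bound has not been improved by a polynomial factor for any polynomial relation between $n$ and $r$. Even the sparsification-based algorithms~\cite{Qua24,BT25} scan the ground set $\tO(1/\epsilon)$ times. \emph{Does an exact algorithm need to look at every element $\sqrt r$ times?}

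\paragraph{Dynamic Oracle.} A small number of queries need not give a fast algorithm, because a query can be a large set. Blikstad, Mukhopadhyay, Nanongkai, and Tu~\cite{BMNT23} proposed the following model to account for this.

\begin{definition}[Dynamic rank oracle~\cite{BMNT23}]
The algorithm owns a collection of \emph{query-sets}, initially only $\emptyset$. One operation either reads the rank of a query-set, or creates a new query-set from any existing one by inserting or deleting a single element. Old query-sets stay available.
\end{definition}

They showed that $\tO(n\sqrt r)$ time and operations suffice in this model too. For the union of a constant number of matroids they obtained $\tO(n+r\sqrt r)$, which is nearly linear on dense inputs. They asked for better matroid intersection algorithms, in their model or even in the traditional one.

\paragraph{Algorithms.} We give better algorithms in both models.

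\begin{theorem}\label{thm:main}
Matroid intersection can be solved exactly, with high probability,
\begin{enumerate}[(I),noitemsep]
\item in $\tO(nr^{1/3}+n^{2/3}r)$ time and dynamic rank queries, and
\item in polynomial time with $\tO(n+\min\{(nr)^{3/4},\,r^2\})$ traditional rank queries.
\end{enumerate}
\end{theorem}

\begin{table}[ht]
\centering
\caption{The bounds at several densities, up to logarithmic factors.}
\smallskip
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{l|cccc}
 & $n=r^{5/4}$ & $n=r^{3/2}$ & $n=r^{7/4}$ & $n\ge r^2$\\\hline
previous, both models~\cite{CLSSW19,BMNT23} & $r^{7/4}$ & $r^2$ & $r^{9/4}$ & $nr^{1/2}$\\
time and dynamic rank queries (I) & no gain & no gain & $r^{13/6}$ & $nr^{1/3}$\\
traditional rank queries (II) & $r^{27/16}$ & $r^{15/8}$ & $r^2$ & $n$
\end{tabular}
\end{table}

Graphic, partition, and scheduling matroids have dynamic rank oracles with polylogarithmic time per operation~\cite[Appendix~B]{BMNT23}. Part~(I) therefore gives the following.

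\begin{corollary}
Colorful spanning tree, graphic matroid intersection, and maximum forest with deadlines can be solved with high probability in $\tO(|E||V|^{1/3}+|E|^{2/3}|V|)$ time. On simple graphs this is $\tO(|E|^{2/3}|V|)\le\tO(|V|^{7/3})$.
\end{corollary}

The algorithms of~\cite{GS85,GX89,BMNT23} for these problems take $\tO(|E|\sqrt{|V|})$ time, which is $\tO(|V|^{5/2})$ on dense graphs.

\paragraph{Optimality and Limitations.} For $n\ge r^2$, part~(II) is tight up to logarithmic factors. Indeed, two matroids of rank at most one have a nonempty common independent set if and only if their sets of non-loops intersect, and each rank query reveals one bit. So $\Omega(n)$ queries are needed, by the randomized communication lower bound for set disjointness~\cite{KS92}. Adding common coloops extends this to all $r\le n/2$.

The result one would like is $\tO(n)$ in both models for all $r$. We prove this only for traditional queries and $r\le\sqrt n$. When $n=O(r)$ we do not improve on $\tO(n^{3/2})$, and we do not improve the matroid union bounds of~\cite{BMNT23}. Also, the earlier $\tO(n\sqrt r)$ algorithms are deterministic, and ours are not.

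\subsection{Techniques}

\paragraph{Adaptive Sampling.} We solve the problem on a small sample and enlarge the sample with elements that violate the dual solution. This is Clarkson's method~\cite{Cla95}, applied to matching by Assadi~\cite{Ass24} and to matroid intersection by Quanrud~\cite{Qua24}. These last two algorithms are the closest to ours. They scan the whole input in each round, and our contribution is to avoid the scan.

\paragraph{Few Patterns.} We \emph{predict} how the dual solution covers each element, using the halving algorithm from online learning (see~\cite{Lit88}), and pay only for wrong predictions. A new structural theorem shows that most elements of a suitable optimal solution are predictable. Its proof uses an argument of Razborov~\cite{Raz92}, devised to show that submodular complexity measures cannot prove super-linear formula lower bounds.

\paragraph{Search Trees.} In the dynamic model we find wrong predictions with a variant of the binary search trees and periodic rebuilding of~\cite{BMNT23}. Our trees age with the \emph{number} of augmentations, regardless of their lengths.

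\subsection{Organization}

Section~\ref{sec:overview} is an overview and Section~\ref{sec:prelim} collects the tools we use. Section~\ref{sec:patterns} proves the structural theorem. Section~\ref{sec:alg} describes and analyzes the algorithm, and Sections~\ref{sec:static} and~\ref{sec:dynamic} implement it in the two models. Section~\ref{sec:open} lists open problems.

\section{Technical Overview}\label{sec:overview}

Let $S_0$ be a common independent set that is $\Delta$ short of optimal. We want to halve this gap.

\paragraph{Covers and Violators.} We keep an optimal solution for a small \emph{core} $C\subseteq U$. Its optimality is certified by a \emph{cover}: a flat $A^1$ of $\cM_1$ and a flat $A^2$ of $\cM_2$ with $C\subseteq A^1\cup A^2$. An element outside both flats is a \emph{violator}. A violator joins the core with a probability that doubles every time it is caught. Until the gap is halved, each cover has more than $\Delta/2$ violators in an optimal solution $S^*$, so $\tO(r/\Delta)$ rounds suffice.

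\paragraph{Prediction.} Suppose that we guess for each element a flat that contains it. Two rank queries verify all the guesses, and binary search finds each wrong one. We guess by majority vote among the elements of $S_0$ that have so far been on the same side as the given element. After $O(\log r)$ mistakes no voter is left, and we give up on the element.

Why do we rarely give up on elements of $S^*$? In bipartite matching, $S_0\oplus S^*$ can be taken to consist of $\Delta$ paths, and a nearly optimal cover switches sides only $O(\Delta)$ times along them. So $h$ covers cut the paths into $O(h\Delta)$ pieces, and the elements of a piece behave alike. For general matroids this argument fails, since a cut of small rank can be crossed by many edges of the paths. Theorem~\ref{thm:patterns} shows that the conclusion survives with a loss of $O(\log^2 n)$.

We still cannot afford to lose even a small fraction of $S^*$. We therefore run polylogarithmically many predictors and assign each round to a random one, at geometrically decreasing rates. Elements that are hard to predict survive only in rarely used predictors. Few of them are in $S^*$, so few inspections suffice.

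\paragraph{Dynamic Oracle.} Elements with similar predictions share a search tree. If the trees are rebuilt every $\kappa$ augmentations, then finding a mistake costs $\tO(\kappa)$, for a total of $\tO(n\kappa+n\Delta/\kappa)$. For $\Delta\le r^{2/3}$ and $\kappa=r^{1/3}$ this is $\tO(nr^{1/3})$. For larger $\Delta$ there are only $\tO(r^{1/3})$ rounds, and we can scan. The term $n^{2/3}r$ balances the cost of having many trees against the cost of moving elements between them.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.} We write $\rank_i$ and $\sspan_i$ for rank and span in $\cM_i$, $\oplus$ for symmetric difference, and $\one_X$ for the indicator vector of $X$. Logarithms are binary, and $n\ge2$. In the dynamic model, ``time'' includes oracle operations.

The greedy algorithm finds a common independent set of size at least $r/2$ in $O(n)$ time. So we may assume $r\ge1$, and we know an upper bound on $r$ that is at most $2r$. We truncate both matroids to that rank. This estimate replaces $r$ whenever we set a parameter, which changes only constant factors.

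\paragraph{Exchange Graph.} Let $S\in\cI_1\cap\cI_2$ and $S\subseteq C\subseteq U$. The exchange graph $G_C(S)$ has vertex set $C\cup\{\src,\snk\}$. For $u\in S$ and $e\in C\setminus S$, it contains the edge $(u,e)$ if $S-u+e\in\cI_1$, the edge $(e,u)$ if $S-u+e\in\cI_2$, the edge $(\src,e)$ if $S+e\in\cI_1$, and the edge $(e,\snk)$ if $S+e\in\cI_2$. Exchanging along a shortest $(\src,\snk)$-path gives a common independent set of size $|S|+1$~\cite[Chapter~41]{Sch03}.

\begin{lemma}[{\cite[Lemma~5.2]{BMNT23}}]\label{lem:bfs}
In the dynamic model, $\tO(|C|)$ time suffices to find the vertices reachable from $\src$ in $G_C(S)$, and a shortest $(\src,\snk)$-path if there is one.
\end{lemma}

\begin{lemma}[\cite{CLSSW19}; see also \cite{HK26}]\label{lem:approx}
A common independent set of size at least $(1-\epsilon)r$ can be found in polynomial time with $\tO(n/\epsilon)$ rank queries.
\end{lemma}

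\begin{lemma}[Binary search~\cite{CLSSW19,Ngu19}]\label{lem:bs}
Let $I$ be independent in a matroid. With $O(\log n)$ rank queries we can find, or rule out, (a)~an element of a given set that lies outside $\sspan(I)$, or (b)~for a given $e\notin I$, an element $u$ of a given subset of $I$ such that $I-u+e$ is independent.
\end{lemma}

\begin{fact}[{\cite[Theorem~39.13]{Sch03}}]\label{fact:unique}
Let $I$ be independent in a matroid and $|J|=|I|$. Join $u\in I\setminus J$ to $e\in J\setminus I$ if $I-u+e$ is independent. If this graph has exactly one perfect matching, then $J$ is independent.
\end{fact}

\paragraph{Covers.} Suppose that $G_C(S)$ has no $(\src,\snk)$-path, and let $Y$ be the set of elements of $S$ reachable from $\src$. The \emph{cover} is the pair
\[
A^1=\sspan_1(S\setminus Y),\qquad A^2=\sspan_2(Y),
\]
with spans taken in $U$. The elements of $U\setminus(A^1\cup A^2)$ are the \emph{violators}.

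\begin{lemma}\label{lem:cover}
(a)~An element of $C$ is reachable if and only if it is outside $A^1$, and no element of $C$ is a violator. (b)~Every optimal solution contains at least $r-|S|$ violators. (c)~If $C$ grows and there is still no $(\src,\snk)$-path, then $Y$ and $A^2$ can only grow and $A^1$ can only shrink.
\end{lemma}

\begin{proof}
Part~(a) is clear for elements of $S$. An element $e\in C\setminus S$ has an in-edge from $Y\cup\{\src\}$ exactly when $S+e\in\cI_1$ or its $\cM_1$-circuit in $S+e$ meets $Y$, that is, when $e\notin A^1$. In that case $S+e\notin\cI_2$ and the whole $\cM_2$-circuit of $e$ is reachable, so $e\in A^2$. For~(b), a common independent set has at most $|S\setminus Y|$ elements in $A^1$ and at most $|Y|$ in $A^2$. For~(c), the old exchange graph is a subgraph of the new one.
\end{proof}

\paragraph{Lov\'asz Extension.} Let $g:2^W\to\mathbb{R}$ be submodular with $g(\emptyset)=g(W)=0$. For $y\in\mathbb{Z}^W$ put $\hat g(y)=\sum_{\theta\in\mathbb{Z}}g(\{y>\theta\})$. Then $\hat g(\one_X)=g(X)$ and $\hat g(y+\one_W)=\hat g(y)$. The Lov\'asz extension is convex and positively homogeneous~\cite{Lov83}, so $\hat g(y+y')\le\hat g(y)+\hat g(y')$.

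\section{Few Patterns in a Nearest Optimum}\label{sec:patterns}

This section proves the structural result behind our predictions. Given sets $X_1,\dots,X_h$, the \emph{pattern} of an element $e$ is $\{i: e\in X_i\}$.

\begin{theorem}\label{thm:patterns}
Let $S\in\cI_1\cap\cI_2$, and let $S^*$ be an optimal solution with $|S^*\cap S|$ as large as possible. For $X\subseteq S\cup S^*$ define
\[
\slack(X)=\rank_1(X)+\rank_2((S\cup S^*)\setminus X)-|S|.
\]
Let $X_1,\dots,X_h\subseteq S\cup S^*$ with $h\ge1$, and let $\sigma=\sum_i\slack(X_i)$. For every integer $b\ge1$, only $O(b\,\sigma\log^2n)$ elements of $S^*\setminus S$ have a pattern that is shared by fewer than $b$ elements of $S$.
\end{theorem}

\subsection{Perturbing a Sum of Cuts}

An \emph{atom} is a maximal nonempty set of elements with the same pattern. The last two steps of the next proof are Razborov's argument~\cite{Raz92}. It needs a short list of sets that are cheap together with their complements, and the first step supplies such a list.

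\begin{lemma}\label{lem:razborov}
Let $|W|\le n$, and let $g:2^W\to\mathbb{R}_{\ge0}$ be submodular with $g(\emptyset)=g(W)=0$. For $X_1,\dots,X_h\subseteq W$ put $y=\sum_i\one_{X_i}$ and $\sigma_0=\sum_i g(X_i)$. Then $\hat g(y+\one_Z)=O(\sigma_0\log n)$ for every union of atoms $Z$.
\end{lemma}

\begin{proof}
The function
\begin{equation}\label{eq:psi}
\psi(Z):=\hat g(y+\one_Z)=\sum_{\theta=0}^{h}g\bigl(\{y>\theta\}\cup(Z\cap\{y=\theta\})\bigr)
\end{equation}
is nonnegative and submodular, because each summand is. In particular $\psi(Z\cup Z')$ and $\psi(Z\cap Z')$ are both at most $\psi(Z)+\psi(Z')$. Also $\psi(\emptyset)=\psi(W)=\hat g(y)\le\sigma_0$. Write $\bar Z=W\setminus Z$.

\emph{Parities.} For $J\subseteq\{1,\dots,h\}$ let $z=\sum_{i\in J}\one_{X_i}$, and let $\Pi$ be the set on which $z$ is odd. Then
\[
y+\one_\Pi=(y-z)+2\lceil z/2\rceil,\qquad y+\one_{\bar\Pi}=(y-z)+2\lfloor z/2\rfloor+\one_W .
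\]
Each of $\hat g(\lceil z/2\rceil)$ and $\hat g(\lfloor z/2\rfloor)$ is the sum of every other term of $\hat g(z)$. Hence $\psi(\Pi)$ and $\psi(\bar\Pi)$ are at most $\hat g(y-z)+2\hat g(z)\le2\sigma_0$. For uniformly random $J$, the set $\Pi$ separates two given elements of different atoms with probability $1/2$. By a union bound there are $d=\lceil2\log n\rceil$ such sets $\Pi_1,\dots,\Pi_d$ that have the same atoms as $X_1,\dots,X_h$.

\emph{Random unions.} Let $a_j$ be the expectation of $\psi$ on a uniformly random union of atoms of $\Pi_1,\dots,\Pi_j$, so $a_0\le\sigma_0$. Let $R_0,R_1$ be two independent such unions and let $\Pi=\Pi_{j+1}$. Each of
\[
(R_0\cap\bar\Pi)\cup(R_1\cap\Pi)\qquad\text{and}\qquad(R_0\cup\bar\Pi)\cap(R_1\cup\Pi)
\]
is a uniformly random union of atoms of $\Pi_1,\dots,\Pi_{j+1}$. Their $\psi$-values add up to at most
\[
\psi(R_0\cap\bar\Pi)+\psi(R_0\cup\bar\Pi)+\psi(R_1\cap\Pi)+\psi(R_1\cup\Pi)\le\psi(R_0)+\psi(\bar\Pi)+\psi(R_1)+\psi(\Pi).
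\]
So $a_{j+1}\le a_j+2\sigma_0$, and $a_d\le(2d+1)\sigma_0$.

\emph{Arbitrary unions.} Let $R$ be a uniformly random union of atoms. Then
\[
Z=\bigl(R\cap(\bar R\oplus Z)\bigr)\cup\bigl(\bar R\cap(R\oplus Z)\bigr),
\]
and each of $R$, $\bar R\oplus Z$, $\bar R$, $R\oplus Z$ is a uniformly random union of atoms. Hence $\psi(Z)\le4a_d$.
\end{proof}

\subsection{Counting Atoms}

Let $S,S^*$ be as in Theorem~\ref{thm:patterns}. Put $P=S\setminus S^*$, $Q=S^*\setminus S$, $W=P\cup Q$, and $\delta=|Q|-|P|\ge0$. In both matroids contract $S\cap S^*$ and restrict to $W$, and let $\rho_1,\rho_2$ be the resulting rank functions. Both $P$ and $Q$ are common independent sets of these minors. By the choice of $S^*$, the set $Q$ is the \emph{only} largest one. Let $H$ be the exchange graph of $Q$ in the minors, without $\src$ and $\snk$.

\begin{claim}\label{clm:acyclic}
The set $Q$ spans $W$ in both minors, and $H$ is acyclic.
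\end{claim}

\begin{proof}
Suppose that $Q+p$ is independent in one minor, for some $p\in P$. Then it contains a circuit of the other minor. As $p$ is not a loop, this circuit contains some $q\in Q$, and $Q-q+p$ contradicts the uniqueness of $Q$. Next, a shortest directed cycle of $H$ would have no chords. By Fact~\ref{fact:unique}, exchanging along it would preserve independence in both minors, again contradicting uniqueness.
\end{proof}

We measure the edges of $H$ by the linking functions of the minors (cf.~\cite{Sch79}). For $A\subseteq Q$, $B\subseteq P$, and $X,X'\subseteq W$, define
\[
\lambda_i(A,B)=\rho_i((Q\setminus A)\cup B)-|Q\setminus A|,\qquad
\lambda(X,X')=\lambda_1(X\cap Q,X'\cap P)+\lambda_2(X'\cap Q,X\cap P).
\]
The function $\lambda$ behaves like the rank of a submatrix with rows $X$ and columns $X'$.

\begin{claim}\label{clm:link}
\begin{enumerate}[(a),noitemsep]
\item In each argument, $\lambda$ is monotone, subadditive, and grows by at most one per added element.
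\item If $H$ has no edge from $X$ to $X'$, then $\lambda(X,X')=0$.
\item If $\lambda(Z,X')=0$, then $\lambda(X\cup Z,X'\cup Z')\ge\lambda(X,X')+\lambda(Z,Z')$.
\end{enumerate}
\end{claim}

\begin{proof}
As a function of $B$, $\lambda_i(A,B)$ is the rank function of a contraction. Since $Q$ is spanning, $\lambda_i(A,B)=|A|+\rho_i((Q\cup B)\setminus A)-\rho_i(Q\cup B)$. As a function of $A$, this is the rank function of the dual of the restriction to $Q\cup B$. This proves~(a). Part~(b) holds for singletons by the definition of $H$, and in general by subadditivity.

For~(c), suppose that $\lambda_i(A_2,B_1)=0$ and let $Q'=Q\setminus(A_1\cup A_2)$. Then $Q'\cup B_1$ is spanned by $Q\setminus A_2$, so by monotonicity and submodularity
\begin{align*}
\lambda_i(A_1\cup A_2,B_1\cup B_2)&=\lambda_i(A_1\cup A_2,B_1)+\rho_i(Q'\cup B_1\cup B_2)-\rho_i(Q'\cup B_1)\\
&\ge\lambda_i(A_1,B_1)+\lambda_i(A_2,B_2).
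\end{align*}
By symmetry the same inequality holds if instead $\lambda_i(A_1,B_2)=0$. Apply the first version to $\lambda_1$ and the second to $\lambda_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:patterns}]
For $X\subseteq W$ let
\[
g(X)=\rho_1(X)+\rho_2(W\setminus X)-|Q|=\lambda(W\setminus X,X).
\]
This function is nonnegative and submodular, and $g(\emptyset)=g(W)=0$ by Claim~\ref{clm:acyclic}. Adding $S\cap S^*$ to both $X_i$ and its complement raises the sum of their ranks by at most $|S\cap S^*|$. This gives $g(X_i\cap W)+\delta\le\slack(X_i)$. From now on we intersect each $X_i$ with $W$ and take atoms in $W$. With $y$ and $\psi$ as in Lemma~\ref{lem:razborov},
\begin{equation}\label{eq:small}
(h+1)\delta\le2\sigma,\qquad\hat g(y)\le\sigma,\qquad\psi(Z)=O(\sigma\log n)\ \text{ for every union of atoms } Z.
\end{equation}
For $0\le\theta\le h$ let $L_\theta=\{y=\theta\}$, $L_\theta^+=\{y>\theta\}$, and $L_\theta^-=\{y<\theta\}$. Each atom lies in one level $L_\theta$. Let $\varphi(X)=|X\cap Q|-|X\cap P|$. The number of elements that we have to bound is at most
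\[
\sum_{\text{atoms }D}\max\{\varphi(D),0\}\;+\;(b-1)\cdot(\text{number of atoms}).
\]

\emph{The sum.} Since $P$ and $Q$ are common independent sets,
\[
g(X)\ge|X\cap Q|+|P\setminus X|-|Q|=\varphi(X)-\delta,\qquad g(X)\ge|X\cap P|+|Q\setminus X|-|Q|=-\varphi(X).
\]
Let $Z$ be the union of the atoms with $\varphi>0$. By~\eqref{eq:psi} and~\eqref{eq:small},
\[
\varphi(Z)=\sum_{\theta=0}^h\Bigl(\varphi\bigl(L_\theta^+\cup(Z\cap L_\theta)\bigr)-\varphi(L_\theta^+)\Bigr)\le\psi(Z)+(h+1)\delta+\hat g(y)=O(\sigma\log n).
\]

\emph{The number of atoms.} Fix a topological order of $H$. Consider one level, and drop the subscript $\theta$. Let $F$ consist of the first element of each atom in $L$. We have $\lambda(W,W)=2|P|=|W|-\delta$. By Claim~\ref{clm:link}(a),
\begin{align*}
|W|-\delta&\le|L^+|+|L^-|+\lambda(L\cup L^-,L^+\cup L)\\
&\le|L^+|+|L^-|+\lambda(L^-,L^+\cup L)+\lambda(L,L^+)+\lambda(L,L)\\
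&\le|L^+|+|L^-|+g(L^+\cup L)+g(L^+)+|L\setminus F|+\lambda(L,F).
\end{align*}
Therefore
\begin{equation}\label{eq:firsts}
|F|\le\delta+g(L^+\cup L)+g(L^+)+\lambda(L,F).
\end{equation}

To bound $\lambda(L,F)$, number the atoms $D_1,D_2,\dots$ of $L$ in the order of their first elements, and pad the list with empty sets until its length is a power of two. For an interval $I$ of indices let $D_I=\bigcup_{j\in I}D_j$ and $F_I=F\cap D_I$. If $j\ge j'$, then no edge goes from $D_j$ to the first element of $D_{j'}$. So $\lambda(D_I,F_I)=0$ when $|I|=1$. For a longer dyadic interval $I$, with left half $I'$ and right half $I''$, we have $\lambda(D_{I''},F_{I'})=0$, and thus
\[
\lambda(D_I,F_I)\le\lambda(D_{I'},F_{I'})+\lambda(D_{I''},F_{I''})+\lambda(D_{I'},F_{I''}).
\]
Unfolding this recursion bounds $\lambda(L,F)$ by the sum of $\lambda(D_{I'},F_{I''})$ over all dyadic intervals of length at least two. There are at most $\lceil\log n\rceil$ such lengths. Let $I_1<I_2<\cdots$ be the intervals of the length that contributes most, and put $Z_\theta=\bigcup_jD_{I_j''}$. (If there are no such intervals, put $Z_\theta=\emptyset$.) No edge goes from $D_{I_j'}$ to $F_{I_{j'}''}$ for $j>j'$. Hence monotonicity and repeated use of Claim~\ref{clm:link}(c) give
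\[
g(L^+\cup Z_\theta)\ge\lambda\Bigl(\bigcup_jD_{I_j'},\bigcup_jF_{I_j''}\Bigr)\ge\sum_j\lambda(D_{I_j'},F_{I_j''})\ge\frac{\lambda(L,F)}{\lceil\log n\rceil}.
\]
Now sum~\eqref{eq:firsts} over $\theta$. By~\eqref{eq:psi} and~\eqref{eq:small}, the number of atoms is at most
\[
(h+1)\delta+2\hat g(y)+\lceil\log n\rceil\,\psi\Bigl(\bigcup_\theta Z_\theta\Bigr)=O(\sigma\log^2n).\qedhere
\]
\end{proof}

\section{Matroid Intersection}\label{sec:alg}

Both parts of Theorem~\ref{thm:main} come from one procedure, $\Improve(S_0,\Delta,k)$. Its input is a nonempty common independent set $S_0$ and integers $1\le k\le\Delta\le2r$. It always returns a common independent set of size at least $|S_0|$. It has two more integer parameters $b,\tau\ge1$, which matter only for the running time in the dynamic model.

\begin{lemma}\label{lem:improve}
Suppose that $r-|S_0|\le\Delta$. For any $b,\tau$, with probability at least $1/2$ the output of \Improve{} has size at least $\min\{|S_0|+k,\ r-\Delta/2\}$.
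\end{lemma}

\begin{lemma}\label{lem:static}
\Improve{} can be implemented in polynomial time with $\tO(n+rk\min\{k,r/\Delta\})$ traditional rank queries.
\end{lemma}

\begin{lemma}\label{lem:dynamic}
If $n\ge r^{3/2}$, then for suitable $b,\tau$, \Improve{} can be implemented in $\tO(nr^{1/3}+n^{2/3}r)$ time in the dynamic model.
\end{lemma}

We derive the main theorem first and then turn to the three lemmas.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A \emph{phase} starts from a solution of size at least $r-\Delta$ and calls \Improve{} $O(\Delta/k+\log n)$ times, each time on the previous output. By Lemma~\ref{lem:improve} and a Chernoff bound, with high probability at least $\lceil\Delta/k\rceil$ calls succeed. Then the phase ends with size at least $r-\Delta/2$. We run phases for decreasing powers of two. After the phase with $\Delta=1$ the solution is optimal.

Start from the greedy solution and take $k=\Delta$ in every phase. There are $O(\log^2n)$ calls in total, so Lemma~\ref{lem:static} gives $\tO(n+r^2)$ rank queries, and Lemma~\ref{lem:dynamic} gives~(I) for $n\ge r^{3/2}$. For $n<r^{3/2}$ we have $n\sqrt r\le n^{2/3}r$, and (I) follows from the $\tO(n\sqrt r)$-time algorithm of~\cite{BMNT23}.

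It remains to obtain $\tO(n+(nr)^{3/4})$ rank queries. We may assume $n<r^2$. Let $\Delta_0=(nr)^{1/4}$. By Lemma~\ref{lem:approx} we reach size $r-\Delta_0$ with $\tO(nr/\Delta_0)$ queries. In the remaining phases take $k=\min\{\Delta,\lceil\sqrt{n/r}\,\rceil\}$. Each call then uses $\tO(n)$ queries, so these phases use $\tO(n+\Delta_0\sqrt{nr})$. Both $nr/\Delta_0$ and $\Delta_0\sqrt{nr}$ equal $(nr)^{3/4}$.
\end{proof}

\subsection{The Procedure}

Let $\gamma=\Theta(\log^2n)$ be as in Claim~\ref{clm:deaths} below, and set
\[
\mu=\lceil\log n\rceil+1,\qquad T=\lceil64\mu r/\Delta\rceil,\qquad\Lambda=\lceil\log T\rceil,\qquad\eta=\lceil16\mu\gamma(\Lambda+1)\rceil .
\]
The procedure maintains a core $C$ and a common independent set $S\subseteq C$, both initially $S_0$. It runs for at most $T$ rounds, and each round computes a cover $(A^1,A^2)$. The \emph{side} of $u\in S_0$ in that round is $1$ if $u\in A^1$, and $2$ otherwise. By Lemma~\ref{lem:cover}(a), an element of side $i$ lies in $A^i$. An \emph{epoch} is a maximal run of rounds whose covers come from the same $S$. There are at most $m:=\min\{k,T\}$ epochs. By Lemma~\ref{lem:cover}(c), within an epoch a side can change only from $1$ to $2$.

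\paragraph{Colors.} For each \emph{level} $\ell\in\{0,\dots,\Lambda\}$ there are $\eta$ \emph{colors}, each with probability $2^{-\ell-1}/\eta$. There are $\tO(1)$ colors, and their probabilities sum to less than one. Each color $c$ has its own predictor, which sees only the rounds of color $c$. We group the epochs that contain such rounds into \emph{windows} of $\tau$ consecutive ones.

The predictor keeps two partitions of $S_0$. Two elements are in the same \emph{class} if they had equal sides in all rounds of color $c$ so far. They are in the same \emph{block} if they had equal sides in all rounds of color $c$ so far in the current window. Thus each class lies inside a block. A block is \emph{small} if it has fewer than $b$ elements, and \emph{large} otherwise. Each $e\notin C$ is initially \emph{live} for $c$ and has a class $K_c(e)$, initially $S_0$. An element that enters the core is no longer tracked by any color.

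\paragraph{One Round.}
\begin{enumerate}
\item\label{st:augment} Augment $S$ along shortest paths of $G_C(S)$ until no $(\src,\snk)$-path remains. Return $S$ as soon as $|S|=|S_0|+k$. Otherwise compute the cover and the sides.
\item Draw a random color $c$, and update its classes and blocks. With the leftover probability no color is drawn and the round ends.
\item\label{st:predict} For each $e$ live for $c$, \emph{predict} the side $i$ held by the majority of $K_c(e)$, with ties going to $1$. If $e\in A^i$, the \emph{label} of $e$ is $i$. Otherwise $e$ is a \emph{mistake} and its label is $3-i$. Keep in $K_c(e)$ only the members whose side equals the label.
\item\label{st:toss} For each mistake $e$ that is a violator, toss a coin. The $j$-th coin ever tossed for $e$, over all colors, succeeds with probability $\min\{1,2^{j-1}/n\}$. On success, add $e$ to $C$.
\item\label{st:die} If $K_c(e)$ has become empty, then $e$ \emph{dies} for $c$. Otherwise, if $K_c(e)$ lies in a small block for the first time in this window, then $e$ gets a \emph{strike} for $c$. At its $b$-th strike for $c$, it also dies for $c$.
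\item\label{st:cap} If $|C|>N$, return $S$. Here $N=O(rm\log n)$ is four times the bound in Claim~\ref{clm:core}.
\end{enumerate}
After round $T$ we return $S$.

\begin{observation}\label{obs:basic}
A mistake at least halves $K_c(e)$, so there are $\tO(n)$ mistakes in total. In a round of color $c$, a coin is tossed for every violator that is live for $c$. At most $\mu$ coins are tossed for any one element.
\end{observation}

In the rest of this section we analyze the procedure without Step~\ref{st:cap}, and we account for that step at the end.

\subsection{Size of the Core}

\begin{claim}\label{clm:core}
The expected final size of $C$ is $O(rm\log n)$.
\end{claim}

\begin{proof}
The \emph{transcript} is the sequence of pairs $(S,Y)$ that define the covers. By Lemma~\ref{lem:cover}(c), an epoch is determined by its length, its set $S$, and the round (if any) in which each element of $S$ enters $Y$. So the number $\Gamma$ of possible transcripts satisfies $\ln\Gamma=O(rm\log n)$.

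Fix a possible transcript $\pi$. Call a toss for $e$ in round $t$ \emph{$\pi$-early} if $e$ is a violator in some round of $\pi$ later than $t$. This depends only on $\pi$, $e$, and $t$. Let $w_\pi$ be the sum of the success probabilities of the $\pi$-early tosses, and let $\chi_\pi$ be the indicator that all of them fail. Since $(1-p)\exp(p)\le1$, revealing the tosses one at a time shows that $\E[\chi_\pi\exp(w_\pi)]\le1$.

Let $\pi^*$ be the actual transcript. Core elements are never violators, so $\chi_{\pi^*}=1$. Hence $\E[\exp(w_{\pi^*})]\le\Gamma$, and $\E[w_{\pi^*}]\le\ln\Gamma$ by Jensen's inequality. All tosses for an element except the last are $\pi^*$-early. The success probability of the last one is either $1/n$ or at most twice that of the one before. So the expected sum of all success probabilities, which equals $\E|C\setminus S_0|$, is at most $3\ln\Gamma+1$.
\end{proof}

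\subsection{Number of Rounds}

Assume $r-|S_0|\le\Delta$, and fix an optimal solution $S^*$ with $|S^*\cap S_0|$ as large as possible. Call a round \emph{open} if it computes a cover and has $r-|S|>\Delta/2$ at that time. The open rounds form an initial segment. Let $v_t$ be the number of violators in $S^*$ in round $t$ if this round is open, and $0$ otherwise. By Lemma~\ref{lem:cover}(b), $v_t>\Delta/2$ in open rounds. Note that $v_t$ is determined before the color of round $t$ is drawn.

\begin{claim}\label{clm:deaths}
There is $\gamma=\Theta(\log^2n)$, depending only on $n$, such that for every color $c$ at most $\gamma\sum_{t\text{ of color }c}v_t$ elements of $S^*$ die for $c$ in open rounds.
\end{claim}

\begin{proof}
Consider an open round $t$ of color $c$. Extend the labels of Step~\ref{st:predict} to all of $S_0\cup S^*$, by giving each unlabeled element the label $1$ if it is in $A^1$ and $2$ otherwise. On $S_0$, labels are sides. Let $X_t$ be the set of elements of $S_0\cup S^*$ with label $1$. An element with label $i$ lies in $A^i$ unless it is one of the $v_t$ violators. So, with respect to $S_0$ and $S^*$,
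\[
\slack(X_t)\le|S|+v_t-|S_0|\le\Delta+v_t\le3v_t .
\]

The set $K_c(e)$ consists of the elements of $S_0$ that have agreed with all labels of $e$ in color $c$. If it becomes empty, no element of $S_0$ shares the pattern of $e$ with respect to the sets $X_t$. By Theorem~\ref{thm:patterns} with threshold $1$, this happens to $O(\log^2n)\sum_tv_t$ elements of $S^*$.

If $e$ gets a strike in some window, then fewer than $b$ elements of $S_0$ share its pattern with respect to the sets $X_t$ of that window. Apply Theorem~\ref{thm:patterns} with threshold $b$ to each window. The elements of $S^*$ get $O(b\log^2n)\sum_tv_t$ strikes in open rounds, so $O(\log^2n)\sum_tv_t$ of them get $b$ strikes.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:improve}]
Let $V=\sum_tv_t\le Tr$. We show that $\E V\le8\mu r$.

Say that an element has \emph{faded} at level $\ell$ if it has died for at least half of the colors of that level. Let $f_\ell$ be the number of elements of $S^*$ that fade at level $\ell$ in open rounds, and put $f_{-1}=r$. A round gets a color of level $\ell$ with probability $2^{-\ell-1}$, independently of the past. So for $0\le\ell\le\Lambda$, Claim~\ref{clm:deaths} gives
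\begin{equation}\label{eq:faded}
\E f_\ell\le\frac{2\gamma}{\eta}\,\E\Bigl[\sum_{t\text{ of level }\ell}v_t\Bigr]=\frac{\gamma}{\eta}\,2^{-\ell}\,\E V .
\end{equation}

The quantity $V$ counts the pairs $(e,t)$ in which $e\in S^*$ is a violator in the open round $t$. The \emph{type} of such a pair is the least level at which $e$ has not faded before round $t$, or $\Lambda+1$ if there is none. Let $V_\ell$ count the pairs of type $\ell$.

Let $\ell\le\Lambda$. Given the past, a pair of type $\ell$ leads to a coin toss with probability at least $2^{-\ell-2}$. At most $f_{\ell-1}$ elements occur in pairs of type $\ell$, and each of them gets at most $\mu$ tosses. Hence $\E V_\ell\le2^{\ell+2}\mu\,\E f_{\ell-1}$. Also $V_{\Lambda+1}\le Tf_\Lambda\le2^\Lambda f_\Lambda$. With~\eqref{eq:faded} we obtain
\[
\E V\le4\mu r+(\Lambda+1)\frac{8\mu\gamma}{\eta}\,\E V\le4\mu r+\frac12\,\E V ,
\]
and so $\E V\le8\mu r$.

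If all $T$ rounds are open, then $V>T\Delta/2\ge32\mu r$. By Markov's inequality this has probability at most $1/4$. If some round is not open, then $|S|$ has reached $|S_0|+k$ or $r-\Delta/2$. Finally, by Claim~\ref{clm:core} and Markov's inequality, Step~\ref{st:cap} changes the run with probability at most $1/4$.
\end{proof}

\section{Implementation with a Traditional Rank Oracle}\label{sec:static}

\begin{proof}[Proof of Lemma~\ref{lem:static}]
Only Steps~\ref{st:augment}, \ref{st:predict}, and~\ref{st:toss} use the oracles.

For Step~\ref{st:predict}, apply Lemma~\ref{lem:bs}(a) repeatedly to the elements with prediction $1$ and $I=S\setminus Y$ in $\cM_1$, and to those with prediction $2$ and $I=Y$ in $\cM_2$. This takes $O(\log n)$ queries per round and per mistake. Step~\ref{st:toss} needs one more query per mistake. By Observation~\ref{obs:basic}, the total is $\tO(T+n)=\tO(n)$.

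For Step~\ref{st:augment}, we keep the set of reached vertices from one round to the next, and reset it only when $S$ changes. Let $Y$ be the reached part of $S$. Using Lemma~\ref{lem:bs}(a), we repeatedly look for an unreached $e\in C\setminus S$ outside $\sspan_1(S\setminus Y)$, and mark it as reached. If $S+e\in\cI_2$, then $\snk$ is reachable, and we augment using Lemma~\ref{lem:bfs}. Otherwise we add the out-neighbors of $e$ in $S\setminus Y$ to $Y$, using Lemma~\ref{lem:bs}(b). When no such $e$ is left, we have the whole reachable set. By Lemma~\ref{lem:cover}(a), it also gives the sides.

Each core element is reached at most once between augmentations. So Step~\ref{st:augment} takes $\tO(T+kN)$ queries in total, and $N=\tO(r\min\{k,r/\Delta\})$.
\end{proof}

\section{Implementation with a Dynamic Rank Oracle}\label{sec:dynamic}

In this section we prove Lemma~\ref{lem:dynamic}. Let $n\ge r^{3/2}$, and set
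\[
x=\max\{r^{1/3},\,r/n^{1/3}\},\qquad\kappa=\lceil r^{1/3}\rceil,\qquad\tau=\lceil\sqrt r/x\rceil,\qquad b=\lceil x^2/\sqrt r\,\rceil .
\]
We want time $\tO(nx)$. Since $r^{1/3}\le x\le\sqrt r$ and $kT=\tO(r)$, we have
\begin{equation}\label{eq:params}
m=\tO(\sqrt r),\qquad m/\tau=\tO(x),\qquad b\tau=O(x),\qquad r^{5/2}/b\le r^3/x^2\le nx,\qquad r^2\le nx .
\end{equation}

We implement Step~\ref{st:augment} by running Lemma~\ref{lem:bfs} from scratch in each round and after each augmentation. This takes $\tO((T+k)N)=\tO(rkT)=\tO(r^2)$ time. In each round we also spend $\tO(r)$ time to update classes and blocks and to build query-sets for $S\setminus Y$ and $Y$, which is $\tO(r^2)$ in total. After that, testing whether one element lies in $A^1$ or $A^2$ takes $O(1)$ time.

If $\Delta>r^{2/3}$, we test every element in every round, in total time $\tO(nT)=\tO(nr^{1/3})$, and we are done. So assume $\Delta\le r^{2/3}$. It remains to find the mistakes without visiting the other elements.

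\subsection{Search Trees with an Outdated Solution}

We keep a \emph{reference set} $R$, initially $S_0$, and reset it to $S$ whenever $|S|-|R|>\kappa$. It is a common independent set inside the core, and it does not change within an epoch. By Lemma~\ref{lem:cover}(a), $|R\cap A^1|+|R\cap A^2|\ge|R|$, while $\rank_1(A^1)+\rank_2(A^2)=|S|$. Since $|R\cap A^i|\le\rank_i(A^i)$ for both $i$,
\begin{equation}\label{eq:stale}
\rank_i(A^i)-|R\cap A^i|\le\kappa\qquad(i=1,2).
\end{equation}

A \emph{bin} stores a set $D\subseteq U\setminus C$ in a binary trie of depth $O(\log n)$ on the names of the elements. Each nonempty node $z$ holds, for both matroids, the query-set $R\cup D_z$, where $D_z$ is the set of elements below $z$. Given a query-set for $R$, an insertion or deletion takes $O(\log n)$ time. When $R$ changes we rebuild all bins.

\begin{lemma}\label{lem:search}
After $\tO(r)$ preprocessing time per round, we can list and remove the elements of $D\setminus A^i$, for any bin $D$ and $i\in\{1,2\}$, in $\tO(\kappa)$ time per listed element plus
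\begin{enumerate}[(a),noitemsep]
\item $O(r)$ time in general (a \emph{full search}), or
\item $O(\kappa+\rank_1(A')-\rank_1(A^1))$ time if $i=1$ and $D\subseteq A'$, where $A'$ is the flat $A^1$ of the previous round of the same color and that round is in the current epoch (a \emph{partial search}).
\end{enumerate}
\end{lemma}

\begin{proof}
Work in $\cM_i$ and write $A=A^i$. If $i=2$ or there is no previous round as in~(b), put $A'=A$. In all cases $A\subseteq A'$, both flats satisfy~\eqref{eq:stale}, and we know bases of both inside $S$. Build an independent set $B\subseteq C$ greedily, by scanning in this order $R\cap A$, the basis of $A$, $R\cap A'$, the basis of $A'$, and $R$. This takes $\tO(r)$ time. Then $B\cap A$ is a basis of $A$, and $B\cap A'$ is a basis of $A'$. By~\eqref{eq:stale}, the second and fourth scans each add at most $\kappa$ elements. Since $B$ spans $R$, we have $|B|\ge|R|$, and so $|B\oplus R|\le4\kappa$.

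An element of $\sspan(B)$ is spanned by a unique minimal subset of $B$. Hence $e\notin A$ if and only if $e\notin\sspan(B)$, or $e\notin\sspan(B-u)$ for some $u\in B\setminus A$. If $e\in A'$, it suffices to try the sets $B-u$ with $u\in(B\cap A')\setminus A$, and there are $\rank_i(A')-\rank_i(A)$ of them.

We turn the query-set at the root into $B\cup D$ in $O(\kappa)$ time. For each set $B'$ to be tried, $O(1)$ further operations decide whether $\rank_i(B'\cup D)>|B'|$, that is, whether some element of $D$ is outside $\sspan(B')$. If so, we walk down the trie to such an element, turning $R\cup D_z$ into $B'\cup D_z$ in $O(\kappa)$ time at each node that we inspect. We delete the element from the trie and from $B\cup D$, and try $B'$ again.
\end{proof}

\subsection{Assigning Elements to Bins}

Fix a color $c$. There are only $\tO(1)$ colors, so it suffices to handle this one in $\tO(nx)$ time. Below, ``round'' means a round of color $c$.

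Each large block owns a bin, whose side is the current side of the block. When a block splits, its bin passes to the larger part, or is discarded if that part is small. The other part gets a new bin if it is large. Each window starts afresh with the single block $S_0$. There are also two \emph{overflow bins}, with fixed sides $1$ and $2$. The bin of a class is the bin of its block if that block is large, and otherwise the overflow bin of the class's current side. Between rounds, each live element $e$ is stored in the bin of $K_c(e)$, and each class has a list of its live elements.

In a round, each class hands its list to its majority part. If that part has a different bin, we move the listed elements there. Now every live element is in a bin whose side is its prediction. We find the mistakes in a bin of side $i$ as follows.
\begin{itemize}
\item Test individually the elements that entered the bin since the previous round's search, and remove those outside $A^i$. For a new bin this is all we do.
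\item If this is the first round of an epoch, or the side of the bin has changed since the previous round, run a full search.
\item Otherwise, every remaining element lies in the current $A^i$ or lay in $A^i$ in the previous round. If $i=2$, there are no further mistakes, because $A^2$ has only grown. If $i=1$, all remaining elements lie in $A'$, and we run a partial search.
\end{itemize}
Each mistake then moves to the list and the bin of the minority part of its class, unless it dies or enters the core. An element that gets a strike has been moved in that round, so strikes are recorded at no extra cost.

\begin{proof}[Proof of Lemma~\ref{lem:dynamic}]
We bound the remaining costs for color $c$, using~\eqref{eq:params}.

\emph{Moves.} A move, together with the individual test that it causes, takes $\tO(1)$ time. Consider the bin that holds $e$ at the end of each round. Within a window, the blocks containing $K_c(e)$ are nested. As long as they are large, the bin changes only when the block at least halves. This gives $O(\log n)$ changes in each of at most $\lceil m/\tau\rceil$ windows. The block becomes small in at most $b$ windows, by Step~\ref{st:die}. For the rest of such a window, the bin changes only when the label of $e$ does. The labels of a live $e$ are the sides of any member of $K_c(e)$, so they change at most twice per epoch. Finally, each mistake causes $O(1)$ extra moves. So $e$ moves $\tO(1+m/\tau+b\tau)=\tO(x)$ times.

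\emph{Rebuilding.} The set $R$ changes at most $k/\kappa\le r^{1/3}$ times, and each rebuild takes $\tO(n)$ time.

\emph{Listing mistakes.} There are $\tO(n)$ mistakes, and each costs $\tO(\kappa)$ by Lemma~\ref{lem:search}.

\emph{Other search costs.} Within a window, a further bin is created only when a block splits into two large parts. So a window uses $O(1+r/b)$ bins. The side of a bin changes at most once within an epoch, so the bin undergoes at most two full searches per epoch. The rank differences in its partial searches add up to at most $r$ per epoch. By Lemma~\ref{lem:search}, the total is
\[
O\bigl((1+r/b)(mr+T\kappa)\bigr)=\tO\bigl((1+r/b)\,r^{3/2}\bigr)=\tO(nx).\qedhere
\]
\end{proof}

\section{Open Problems}\label{sec:open}

The main question remains whether matroid intersection can be solved with $\tO(n)$ rank queries for all $r$, and then with $\tO(n)$ dynamic rank queries. We single out three steps.

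\begin{itemize}
\item \textbf{Sparse Instances.} Do $n^{3/2-\Omega(1)}$ rank queries suffice when $n=O(r)$? Our core always contains $\Omega(r)$ elements, so our approach gives nothing here.
\item \textbf{Matching Matroid Union.} Do $\tO(n+r\sqrt r)$ rank queries suffice? Our $r^2$ term comes from solving the problem on a core that may have about $r^{3/2}$ elements.
\item \textbf{Dense Instances with a Dynamic Oracle.} Is $\tO(n+\mathrm{poly}(r))$ time possible? Our algorithm makes only $\tO(n)$ mistakes, so it would be enough to locate each of them in amortized polylogarithmic time.
\end{itemize}

\end{document}
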